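\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{keylemma}{Key Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\td}{\operatorname{td}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\F}{\mathcal F}
\newcommand{\sub}[2]{\par\medskip\noindent #1)\ \ \emph{#2}\par\nobreak\medskip}

\title{\bf Elementary equivalence versus isomorphism\\ over arbitrary base fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This note concerns the question whether the first order theory of a function field determines its isomorphism type. We treat it in characteristic zero over an \emph{arbitrary base field}, and give a positive answer apart from one class of function fields of curves.

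By a function field $K|\kappa$ we mean a finitely generated transcendental extension of fields of characteristic zero, with $\kappa$ relatively algebraically closed in $K$. We regard it either as the field $K$, or as the \emph{pair} $(K,\kappa)$, in which a predicate names $\kappa$. Three remarks explain the form of the results.

\smallskip
1) Over number fields and over algebraically closed fields, \textsc{Pop} [P1] proved that the theory of $K$ determines $\td(K|\kappa)$, and that it determines the function field itself if this is of general type. The transcendence degree is read off from Pfister forms, a method which needs $\kappa$ to have finite virtual cohomological dimension.

\smallskip
2) Over a general base the predicate is necessary. For $\kappa=\Q(s_1,s_2,\dots)$, every finite subset of $\kappa$ is fixed by some isomorphism $\kappa(t_1,t_2)\to\kappa(t_1,t_2,t_3)$. So these two fields are elementarily equivalent even with constants from $\kappa$.

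\smallskip
3) \emph{Weak second order} logic is first order logic together with quantifiers over finite relations. It can say that given elements generate the field, which is what one needs in order to describe an isomorphism type.

\smallskip
We call $K|\kappa$ \emph{exceptional} if $\td(K|\kappa)=1$ and no residue field of a place of $K|\kappa$ has an extension of even degree. If $\kappa$ has a finite extension of degree divisible by $4$, then no function field over $\kappa$ is exceptional: by Artin--Schreier, the Sylow $2$-subgroups of its absolute Galois group are infinite. Our results are:

\begin{thmA}[Relative variant]
Let $\kappa$ be any field of characteristic zero, and $K|\kappa$ a function field.
\begin{itemize}
\item[\rm(1)] If $K|\kappa$ is not exceptional, there is a sentence $\theta$ in the language of pairs, with constants from $\kappa$, such that a function field $L|\kappa$ satisfies $\theta$ if and only if $L\cong K$ over $\kappa$.
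\item[\rm(2)] If $\td(K|\kappa)\ge2$ and $\td(\kappa|\Q)$ is finite, then $\theta$ can be chosen without the predicate.
\item[\rm(3)] Let $L|\kappa$ be a function field such that $(K,\kappa)$ and $(L,\kappa)$ are elementarily equivalent with constants from $\kappa$. Then $K\cong L$ over $\kappa$, except possibly if $K|\kappa$ is exceptional of genus one.
\end{itemize}
\end{thmA}

In the second theorem the base field is not named. Moreover, $L$ need not be a function field. It only has to admit a discrete valuation, that is, one with value group $\Z$.

\begin{thmB}[Absolute variant]
Let $\kappa$ be any field of characteristic zero, and $K|\kappa$ a function field with $\td(K|\kappa)\geq2$. Let $L$ be a field which admits a discrete valuation and is elementarily equivalent to the field $K$.
\begin{itemize}
\item[\rm(1)] $K$ and $L$ satisfy the same weak second order sentences.
\item[\rm(2)] If $\kappa$ is algebraic over $\Q$, of finite or infinite degree, then $K\cong L$.
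\item[\rm(3)] If $\kappa$ is algebraically closed, then $L$ is a function field over an algebraically closed field $\lambda$. There are isomorphic function subfields $K_0|\kappa_0$ of $K|\kappa$ and $L_0|\lambda_0$ of $L|\lambda$ with $K=K_0\kappa$ and $L=L_0\lambda$. If $K$ and $L$ have the same cardinality, then $K\cong L$.
\end{itemize}
Moreover, if $\kappa$ is a number field, or is algebraically closed with $\td(\kappa|\Q)$ finite, then a single sentence characterises $K$ among all fields admitting a discrete valuation.
\end{thmB}

Let us mention the closest earlier work. For finitely generated fields, \textsc{Dittmann--Pop} [D--P] obtained a single sentence which works within that class (conditionally in characteristic two), following \textsc{Rumely} [R], \textsc{Poonen} [Po], \textsc{Scanlon} [S] and \textsc{Pop} [P2]. They raise the problem for base fields such as $\mathbb C$, $\mathbb R$ and $\Q_p$. Curves were studied by \textsc{Duret} [Du], \textsc{Pierce} [Pi] and \textsc{Clark} [C]. \textsc{Poonen--Pop} [P--P] define algebraic dependence in pairs, under a cohomological finiteness condition on $\kappa$. \textsc{Becher--Daans--Dittmann} [B--D--D] define the valuation rings of function fields of curves over global fields, and over large fields with an extension of degree divisible by $4$. For pairs of integral domains, one finitely presented over the other, an analogue of Theorem~A\,(1) is due to \textsc{Dittmann--Fehm--Iden} [D--F--I]. Their proof also goes through finite sets, which they obtain from divisibility in the ring.

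The definitions of valuation rings in [D--P] and [B--D--D] use local--global principles, which are not available over an arbitrary base. We define no valuation ring. Instead, an identity for a cubic R\'edei function lets us define power maps on a torus. That these functions are ``exceptional'' covers is classical, see [G--M--S], \S5. Here they take the part which the Frobenius has in the work of \textsc{Pheidas} [Ph]. From the power maps we get all finite subsets of $K$, by a multiplicative form of G\"odel's use of the Chinese remainder theorem.

Theorem~A\,(1) for exceptional function fields remains an {\bf open question}, and so does the case left out in Theorem~A\,(3). The typical exceptional field is $\mathbb C(t)$. For it, the conclusion of our Key Lemma would imply that the theory is undecidable, which to our knowledge is not known.

\section{Detecting enough constants}

``Definable'' always allows parameters. A finite extension of $K$ is identified with some $K^n$ by means of a basis, so that we can speak of definable relations on it. For a function field $K|k$ in one variable, $g$ denotes the genus. For a place $P$ of $K|k$ we write $v_P$ for the normalised valuation, $KP$ for the residue field, and $K_P$ for the completion. We put $\deg x=[K:k(x)]$ for $x\notin k$, and give the constants degree $0$.

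Sections 3 and 4 will work under the following hypothesis on $K$, which may carry additional structure:
\begin{itemize}
\item[$(*)$] \emph{There are a subfield $k$ such that $K|k$ is a function field in one variable with a place of degree one, a non-square $u\in k$, and a definable set $D$ with $\Q(u)\subset D\subset k$.}
\end{itemize}
In this section we obtain $(*)$ in the language of fields when $\td(K|\kappa)\ge2$. The field $k$ itself need not be definable.

\sub{A}{Orthogonality}

Let $K|k$ be a function field in one variable, where $k$ is itself a function field. For $a,b\in K^\times$ write $a\perp b$ if the quaternion algebra $(a,b)$ splits over $K$, that is, if $b$ is a norm from $K(\sqrt a)$. This relation is symmetric and definable. For $S\subset K^\times$, the set $S^\perp$ of the elements orthogonal to all of $S$ is a group containing $K^{\times2}$. Recall that if $a\perp b$, with $v_P(a)$ odd and $v_P(b)$ even, then $b$ is a square in $K_P$. Put
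\[
U=\{z\in K^\times \mid v_P(z)\text{ is even for all }P\}.
\]
We call a subset of $K^\times$ \emph{small} if its image in $K^\times/K^{\times2}$ is finite.

\begin{fact}\label{perp}
In this situation one has:
\begin{itemize}
\item[\rm(1)] If $p\in K^\times\setminus U$, then $p^\perp\cap U$ is small.
\item[\rm(2)] If $S\subset K^\times$ is small, then $S^\perp\not\subset U$.
\item[\rm(3)] If $S\subset k^\times$ is small, then $S^{\perp\perp}\subset U$.
\end{itemize}
\end{fact}

\begin{proof}
To (1): Let $v_P(p)$ be odd. Then $p^\perp\cap U\subset K_P^{\times2}$. The group $U/k^\times K^{\times2}$ embeds in the $2$-torsion of the divisor class group, so it is finite. Further, only finitely many square classes of $k$ become trivial in the finite extension $KP$. This proves (1).

In (2) and (3) we may suppose $S$ finite. Let $h$ be the minimal polynomial of a primitive element of $K(\sqrt S)|K$. Every non-zero value $h(z)$, $z\in K$, is a norm from $K(\sqrt S)$, and therefore lies in $S^\perp$.

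To (2): Let $\Sigma$ be a finite non-empty set of places, outside which $h$ has integral coefficients and unit discriminant. Choose $z$ with poles exactly in $\Sigma$, of such high orders that $h(z)$ has a pole at each place of $\Sigma$. Then $h(z)$ has a zero $P\notin\Sigma$, and $z$ is a simple root of $h$ modulo $P$. If $\pi$ is a uniformiser at $P$, one of $h(z)$ and $h(z+\pi)$ has value $1$ at $P$.

To (3): Here we can take $h\in k[X]$. Let $v_P(y)$ be odd. Being a function field, $KP$ is Hilbertian, see [F--J], Ch.~13. Since $h$ is separable, $Y^2-h(X)$ is irreducible over $KP$. So there is $z\in K$, integral at $P$, such that the residue of $h(z)$ is a non-square. Then $h(z)\in S^\perp$ is not orthogonal to $y$.
\end{proof}

\begin{fact}\label{Pi}
Let $W\subset k^\times$ be definable, and let $\Gamma$ be the group generated by $W$ and $K^{\times2}$. There is a definable set $\Pi\subset U$ which contains every $y\in K^\times$ for which $y^\perp\cap\Gamma$ is not small.
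\end{fact}

\begin{proof}
Fix $w\in K^\times\setminus U$, and put $\mathcal P=w^\perp\setminus U$. By Fact~\ref{perp}\,(1), $\mathcal P$ arises from $w^\perp$ by removing finitely many square classes, so it is definable. A subset $S$ of $U$ is small if and only if $S\subset p^\perp$ for some $p\in\mathcal P$. Indeed, one direction is Fact~\ref{perp}\,(1), and the other is Fact~\ref{perp}\,(2) applied to $S\cup\{w\}$. Now consider the definable set
\[
V=\bigcup_{p\in\mathcal P}(W\cap p^\perp)^{\perp\perp}.
\]
It contains $\Gamma$, because each finite subset of $W$ lies in some $p^\perp$. It is contained in $U$ by Fact~\ref{perp}\,(3). Hence $\Pi=\{y\in K^\times\mid y^\perp\cap V\text{ is not small}\}$ is definable, and $\Pi\subset U$ by Fact~\ref{perp}\,(1).
\end{proof}

\sub{B}{Division polynomials}

To apply Fact~\ref{Pi} we need many elements orthogonal to a given integer. Let $E$ be the elliptic curve $y^2=x^3-x$ over $\Q(i)$, with its complex multiplication by $\Z[i]$. For $0\ne\beta\in\Z[i]$, define $r_\beta\in\Q(i)(X)$ by $r_\beta(x(Q))=x(\beta Q)$.

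\begin{fact}\label{division}
There are non-constant, separable and pairwise coprime polynomials $\Phi_n\in\Q(i)[X]$, indexed by the odd positive integers $n$, such that:
\begin{itemize}
\item[\rm(1)] Up to a square in $\Q(i)(X)$, each $\Phi_n$ is a product of functions $r_\beta-i$.
\item[\rm(2)] If $m\in\Z$ divides $n$, then $\Phi_n$ is a norm from $\Q(i,\sqrt m)(X)$ to $\Q(i)(X)$.
\end{itemize}
\end{fact}

\begin{proof}
Let $\tau_0$ be a point with $x(\tau_0)=i$. The duplication formula gives $2\tau_0=(0,0)$. So $\tau_0$ has order $4$ and is killed by $2(1+i)$. In particular the numbers $x(\tau_0+\tau)$, for $\tau$ of odd order, are pairwise distinct. Put
\[
\Phi_n=\prod_\tau\bigl(X-x(\tau_0+\tau)\bigr),
\]
where $\tau$ runs over the points with annihilator $n\Z[i]$. Such points exist, as $E[n]\cong\Z[i]/n$. The $\Phi_n$ are thus non-constant, separable and pairwise coprime.

To (1): Every ideal dividing $n$ has a generator $\beta\equiv1 \bmod 2(1+i)$, and then $\beta\tau_0=\tau_0$. The function $r_\beta-i$ has degree $|\ker\beta|$, so its zeros are exactly the $x(\tau_0+\tau)$ with $\tau\in\ker\beta$, and they are simple. Its finite poles are double, and its leading term at infinity is $\beta^{-2}X$. Hence $r_\beta-i$ is $\prod_{\tau\in\ker\beta}(X-x(\tau_0+\tau))$ times a square in $\Q(i)(X)$. M\"obius inversion over the ideals dividing $n$ gives (1), and also $\Phi_n\in\Q(i)[X]$.

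To (2): Let $\xi=x(\tau_0+\tau)$ be a root of $\Phi_n$. An automorphism of $\overline\Q$ over $\Q(i,\xi)$ sends $\tau_0+\tau$ to $\pm(\tau_0+\tau)$. It therefore sends the basis $(\tau,i\tau)$ of $E[n]$ to $\pm(\tau,i\tau)$, and fixes the Weil pairing of $\tau$ and $i\tau$. So $\Q(i,\xi)$ contains the $n$-th roots of unity, and with them $\sqrt m$. The minimal polynomial of $\xi$ over $\Q(i)$ is then the norm of its minimal polynomial over $\Q(i,\sqrt m)$.
\end{proof}

\sub{C}{The set $D$}

\begin{theorem}\label{constants}
Let $K|\kappa$ be a function field with $\td(K|\kappa)\ge2$. Then some finite extension of $K$ satisfies $(*)$ in the language of fields.
\end{theorem}

\begin{proof}
Let $k\supset\kappa$ be relatively algebraically closed in $K$, with $\td(K|k)=1$. We may replace $k$ by a finite extension $k'$, then $K$ by $Kk'$, and $\kappa$ by its algebraic closure in $k'$. So we suppose that $i\in\kappa$ and that $K|k$ has a place of degree one. Let $s_0\in k$ have value $1$ for some discrete valuation of $k$ which is trivial on $\kappa$. Let $k_0$ be the algebraic closure of $\Q$ in $k$. There are two cases.
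\begin{itemize}
\item[a)] $k_0$ has an extension of even degree. Then some finite extension $k_0'$ of $k_0$ contains a non-square $u$. Since $k_0'$ is relatively algebraically closed in $kk_0'$, we may suppose that $u$ is a non-square of $k$.
\item[b)] All finite extensions of $k_0$ have odd degree. Then we put $u=s_0$.
\end{itemize}
The algebraic closure of $\kappa(s_0)$ in $K$ is finite over $\kappa(s_0)$. Therefore:
\begin{itemize}
\item[$(\dagger)$] An infinite set of non-constant, separable, pairwise coprime polynomials in $\kappa[s_0]$ is not small.
\end{itemize}

Next we choose a twist of $E$ without non-constant points; twists of this shape go back to \textsc{Denef} [De], see also [MB]. For $e\in k^\times$ let $E^e$ be the curve $ey^2=x^3-x$. The group $E(K\bar k)/E(\bar k)$ is free of finite rank, since it consists of the homomorphisms over $\bar k$ from the Jacobian of $K|k$ to $E$. A point of $E^e(K)\setminus E^e(k)$ gives a non-zero element of this group on which $\operatorname{Gal}(\bar k|k)$ acts by the quadratic character of $e$. So such points exist for only finitely many square classes $e$. By $(\dagger)$ there is $s\in s_0+3\Z$ such that $E^e(K)=E^e(k)$ for $e=s^3-s$. Then
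\[
W=\{x-i\mid (x,y)\in E^e(K),\ x\ne i\}
\]
is a definable subset of $k^\times$. It contains all $r_\beta(s)-i$, because $r_\beta(s)$ is the abscissa of $\beta\cdot(s,1)$.

Let $\Gamma$ and $\Pi$ be as in Fact~\ref{Pi}. By Fact~\ref{division}\,(1), all $\Phi_n(s)$ lie in $\Gamma$. By Fact~\ref{division}\,(2), an odd integer is orthogonal to infinitely many of them, so by $(\dagger)$ it lies in $\Pi$. In case b), every quaternion algebra over $k_0(s)$ splits: by Tsen's theorem it splits over $\overline\Q(s)$, hence over an extension of odd degree. So in that case $\Q(s)^\times\subset\Pi$. Put
\[
D_0=\{y\in K\mid y+2j\in\Pi\ \text{ for } j=0,\dots,4g+4\}.
\]
This set contains the odd integers, and in case b) it contains $\Q(s)\setminus\Q$. Further, $D_0\subset k$. Indeed, a non-constant $y\in D_0$ would have $4g+5$ fibres in which all ramification indices are even. The Hurwitz formula would give $2g-2\ge\frac12(4g+1)\deg y$, which is false.

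Let $D_1\subset k$ be the set of the quotients $(y_1-y_2)/(y_3-y_4)$ with $y_j\in D_0$ and $y_3\neq y_4$. It contains $\Q$. In case a) we take $D=D_1+D_1u+\dots+D_1u^{r-1}$, where $r=[\Q(u):\Q]$. In case b), $D_1$ contains $\Q(s)=\Q(u)$, and we take $D=D_1$.
\end{proof}

\section{Detecting the power maps}

In this section we suppose $(*)$.

\sub{A}{A R\'edei function}

Fix $\alpha\in\bar k$ with $\alpha^2=-3u$. Let $G=K^\times$ if $\alpha\in K$. Otherwise let $G$ be the group of the elements of norm one in $K(\alpha)|K$. The map
\[
q(x)=\frac{x+\alpha}{x-\alpha},\qquad q(\infty)=1,
\]
is a bijection from $T=(K\cup\{\infty\})\setminus\{\pm\alpha\}$ onto $G$. We use it to make $T$ a definable group, written additively, and we denote multiplication by $n$ by $[n]$. The elements of $T$ in $k\cup\{\infty\}$ form a subgroup. Put $T^\circ=T\setminus\{\infty\}$. A direct computation gives, for $x,a\in T^\circ$,
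\[
[3]x=\frac{x^3-9ux}{3(x^2-u)},\qquad
[3]x-[3]a=(x-a)\cdot\frac{(xa+3u)^2-u(x-a)^2}{3\,(x^2-u)(a^2-u)}.
\]
Here and below, the signs $+$ and $-$ between elements refer to the field $K$. Let $N\subset K^\times$ be the group of norms from $K(\sqrt u)$. The last fraction lies in $3N$, and $9\in N$. By iteration, if $n$ is a power of $9$, then $[n]$ maps $T^\circ$ into itself, and
\begin{equation}\label{id}
[n]x-[n]a\in(x-a)N\qquad\text{for all }x,a\in T^\circ.
\end{equation}
A relation of this form lets us evaluate functions. We call $x\in K$ \emph{odd} if $\deg x$ is odd.

\begin{fact}\label{odd}
The following hold:
\begin{itemize}
\item[\rm(1)] Let $x$ be odd, $y\in K$, and $a,b\in k$ with $y-b\in(x-a)N$. Then there is a place $P$ with $x(P)=a$ and $y(P)\in\{b,\infty\}$.
\item[\rm(2)] There is an odd $t$ such that $q(t)$ has a simple zero.
\item[\rm(3)] Every element of $T$ is odd, or is the sum in $T$ of two odd elements.
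\end{itemize}
\end{fact}

\begin{proof}
To (1): The divisor of zeros of $x-a$ has odd degree. So $x-a$ has a zero $P$ for which $v_P(x-a)$ and $[KP:k]$ are both odd. Then $u$ is not a square in $KP$, and all elements of $N$ have even value at $P$. Thus $v_P(y-b)$ is odd, and in particular not $0$.

To (2): Let $P_0$ have degree one. By Riemann--Roch there is $t$ with pole divisor $(2g+1)P_0$. After adding a rational number to $t$, it is unramified above $-\alpha$.

To (3): In $K\bar k$, the function $q(x)$ has the same degree as $x$. Suppose that this degree is even. For almost all $c\in\Q$, the divisors of $q(x)$ and $q(t+c)$ have disjoint supports. Then $q(x)/q(t+c)$ has degree $\deg q(x)+\deg t$, which is odd.
\end{proof}

\sub{B}{The family of power maps}

We fix $t$ as in Fact~\ref{odd}\,(2). We also fix $a_0\in\Q\cap T$ of infinite order in $T$. It exists because $\Q(\alpha)$ contains only finitely many roots of unity.

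\begin{theorem}\label{powers}
There is a set $\mathcal N\subset\Z$, containing all powers of $9$, such that the maps $[n]\colon T\to T$ with $n\in\mathcal N$ form a definable family.
\end{theorem}

\begin{proof}
Let $w\in K$. We call $y\in K$ a \emph{$w$-value} of $x\in T^\circ$ if for all $a,b\in D\cap T$ one has
\begin{equation}\label{value}
w-b\in(t-a)N\quad\Longrightarrow\quad y-b\in(x-a)N.
\end{equation}
Let $\Delta_w$ be the set of all $(x,y)\in T^\circ\times T^\circ$ such that $y$ is the one and only $w$-value of $x$. Let $f_w$ consist of the elements of $\Delta_w$ and of the sums, in the group $T\times T$, of two of them. Finally, let $\mathcal E$ be the family of those $f_w$ which are graphs of endomorphisms $f$ of $T$ with the properties
\begin{itemize}
\item[(i)] $f(a_0)\in D$ and $f(T^\circ)\subset T^\circ$,
\item[(ii)] $f(x)-f(a)\in(x-a)N$ for all $x,a\in T^\circ$.
\end{itemize}
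The family $\mathcal E$ is definable. The theorem follows from two claims.

\smallskip
\emph{Claim 1. If $n$ is a power of $9$, then $[n]\in\mathcal E$.}
\smallskip

Put $w=[n]t$. Suppose that the left hand side of \eqref{value} holds. Fact~\ref{odd}\,(1) gives a place $P$ with $t(P)=a$ and $w(P)\in\{b,\infty\}$. As $w(P)=[n]a\ne\infty$, we get $b=[n]a$. So by \eqref{id}, $[n]x$ is a $w$-value of every $x\in T^\circ$. Hence $\Delta_w$ is contained in the graph of $[n]$.

Now let $x$ be odd, and let $y$ be any $w$-value of $x$. For $a\in\Q\cap T$, the element $b=[n]a$ lies in $\Q(u)\subset D$, and the left hand side of \eqref{value} holds by \eqref{id}. So there is a place $P_a$ with $x(P_a)=a$ and $y(P_a)\in\{[n]a,\infty\}$. These places are distinct, and $y$ has finitely many poles. Thus $y-[n]x$ has infinitely many zeros, and $y=[n]x$. So $\Delta_w$ contains $(x,[n]x)$ for all odd $x$. By Fact~\ref{odd}\,(3), $f_w$ is the graph of $[n]$. We have already seen that $[n]$ satisfies (i) and (ii).

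\smallskip
\emph{Claim 2. Every $f\in\mathcal E$ equals $[n]$ for some $n\in\Z$.}
\smallskip

Put $\gamma=(q(a_0),q(f(a_0)))\in\mathbb G_m^2(\bar k)$, and let $H$ be the Zariski closure of the infinite group generated by $\gamma$. A closed subsemigroup of an algebraic group is a subgroup. So for every $j_0$, the group $H$ is also the closure of $\{\gamma^j\mid j\ge j_0\}$.

Let $x$ be odd, and let $Z_x\subset\mathbb G_m^2$ be the irreducible curve over $\bar k$ with generic point $(q(x),q(f(x)))$. For $j\ge1$, both $a=[j]a_0$ and $b=f(a)=[j]f(a_0)$ lie in $k$, by (i). By (ii) and Fact~\ref{odd}\,(1), for almost all $j$ there is a place at which $(x,f(x))$ takes the value $(a,b)$. So $\gamma^j\in Z_x$ for almost all $j\geq1$. It follows that $H\subset Z_x$, and then that $H=Z_x$.

Thus $H$ is a one-dimensional subtorus, with an equation $Y^m=X^n$ where $m,n$ are coprime. Taking $x=t$ and looking at a simple zero of $q(t)$, we see that $m$ divides $n$. So we may suppose that $m=1$. Then $f(x)=[n]x$ for all odd $x$, and these generate $T$.
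\end{proof}

\section{Generalities about finite sets}

\sub{A}{Coding by the Chinese remainder theorem}

We keep the hypothesis $(*)$ and the notation of Section~3. Divisors are now taken in $K\bar k|\bar k$.

\begin{lemma}\label{rigid}
Let $x_0\in K\setminus k$ and $m>9\deg x_0+4g$. Suppose that $x,x+1\in T^\circ$, and that
\[
\dv q(x+c)\equiv\dv q(x_0+c)\pmod m\qquad\text{for }c=0,1.
\]
Then $x=x_0$.
\end{lemma}

\begin{proof}
Put $\delta=\deg x$ and $\delta_0=\deg x_0$. As $m>\delta_0$, the divisor of $q(x_0)$ is not divisible by $m$, so $x$ is not constant. The set $Z=\{\pm\alpha,\,\pm\alpha-1\}$ has three or four elements. At a place where $x$ has a value in $Z$ and $x_0$ does not, the ramification index of $x$ is divisible by $m$. So the fibres of $x$ above three elements of $Z$ contain at most $3\delta/m+4\delta_0$ places altogether. By the Hurwitz formula they contain at least $\delta+2-2g$ places. Since $m\geq6$, we get $\delta\le8\delta_0+4g$.

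The coefficients of the divisor of $q(x+c)/q(x_0+c)$ are divisible by $m$, and have absolute value at most $\delta+\delta_0<m$. So this function is constant, for $c=0,1$. Therefore $x=\varphi(x_0)$ for a M\"obius transformation $\varphi$ over $\bar k$. The case $c=0$ shows that $\varphi$ fixes $\pm\alpha$, and the case $c=1$ shows that it fixes $\pm\alpha-1$. Hence $\varphi$ is the identity.
\end{proof}

\begin{theorem}\label{coding}
If $K$ satisfies $(*)$, then some definable family of subsets of $K$ contains all the finite ones.
\end{theorem}

\begin{proof}
The integers $m_j=(9^{2^j}+1)/2$ are pairwise coprime. Write $G^e$ for the group of $e$-th powers in $G$. We first show that for $1\le J_0\le J$, the family of groups $G^{2m_j}$, $J_0\le j\le J$, is defined by a formula in which only the parameters depend on $J_0$ and $J$.

Since $q(t)$ has a simple zero, an integer $e$ divides an integer $h$ if and only if $q(t)^h\in G^e$. So by Theorem~\ref{powers}, a fixed formula, with three powers of $q(t)$ as parameters, selects the maps $[n]$, $n\in\mathcal N$, with
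\[
n\mid 3^{2^J},\qquad n^2+1\mid 9^{2^{J+1}}-1,\qquad n^2+1\nmid 9^{2^{J_0}}-1.
\]
The first condition gives $n^2=9^r$, and the third excludes $r=0$. The order of $9$ modulo $9^r+1$ is then $2r$. So the last two conditions say that $r=2^j$ with $J_0\le j\le J$, that is, $n^2+1=2m_j$. Each such $j$ occurs, since $3^{2^j}\in\mathcal N$. Finally, $G^{n^2+1}$ is defined from the map $[n]$.

Now let $A\subset K$ be finite and non-empty. Using one more parameter for a translation, we may suppose that $A\cap k=\emptyset$. Choose $J_0$ such that $m_{J_0}>9\deg x+4g$ for all $x\in A$, and write $A=\{x_j\mid J_0\le j\le J\}$. Take integers $e_j$ with $e_j\equiv1\bmod m_j$, and $e_j\equiv0\bmod m_l$ for the other indices $l$. Put
\[
z_c=\prod_j q(x_j+c)^{e_j}\in G\qquad(c=0,1).
\]
Then $z_c\in q(x_j+c)\,G^{m_j}$ for every $j$. Consider the set of all $x$ with $x,x+1\in T^\circ$ such that, for some $j$ between $J_0$ and $J$,
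\[
\bigl(q(x)/z_0\bigr)^2\in G^{2m_j}\quad\text{and}\quad\bigl(q(x+1)/z_1\bigr)^2\in G^{2m_j}.
\]
The element $x_j$ satisfies these two conditions, and by Lemma~\ref{rigid} no other element does. So this set is $A$, and it is defined by a formula in which only the parameters depend on $A$. It remains to add the empty set to the family.
\end{proof}

\sub{B}{Recognising finiteness}

The family just obtained may have infinite members, and we know nothing about what its formula defines in another field. One argument deals with both points.

Let $\F$ be any family of subsets of an infinite field $L$. Let $\F_n$ be the family of the sets
\[
\{(a_1,\dots,a_n)\in A^n\mid \textstyle\sum_j c^ja_j\in B\},\qquad A,B\in\F,\ c\in L.
\]
If $A$ is finite, the sum is injective on $A^n$ for almost all $c$. So if $\F$ contains all finite subsets of $L$, then $\F_n$ contains all finite subsets of $L^n$; compare [D--F--I], Proposition~3.5.

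Let $\F'$ consist of the empty set and of those $A\in\F$ such that, for every $z\in L$, there are members $<$ and $h$ of $\F_2$ with the following properties:
\begin{itemize}
\item[--] $<$ is a linear order on $A$ with a largest element, and every $a\in A$ which is not the smallest element has an immediate predecessor $a^-$.
\item[--] $h$ is the graph of a map $A\to L$ with $h(a)=h(a^-)^2+z$ for all such $a$.
\end{itemize}
If $\F$ is definable, then so are $\F_n$ and $\F'$, by formulas which depend only on the one for $\F$.

\begin{lemma}\label{finite}
Let $L$ admit a discrete valuation $v$. Then all members of $\F'$ are finite. If $\F$ contains all finite subsets of $L$, then so does $\F'$.
\end{lemma}

\begin{proof}
The second assertion is clear. For the first, take $z$ with $v(z)=-1$. Then $v(x^2+z)$ equals $-1$ if $v(x)\ge0$, and equals $2v(x)$ if $v(x)<0$. If $A\in\F'$ were infinite, its largest element $a$ would have an infinite chain of immediate predecessors. This would give $v(h(a))\le-2^j$ for all $j$, which is impossible.
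\end{proof}

\begin{theorem}\label{transfer}
Let $K$ be a function field, possibly with additional structure, in which some definable family contains all finite subsets. Let $\psi$ be a weak second order sentence which is true in $K$. Then there is a first order sentence $\psi^*$, true in $K$, which implies $\psi$ in every structure $L$ of the same language whose underlying field admits a discrete valuation.
\end{theorem}

\begin{proof}
Let $\F(c)$ be the family, $c$ being the tuple of parameters. The sentence $\psi^*$ says that there is a tuple $c$ with the following two properties. First, $\F(c)'$ is closed under adjoining one element. Second, $\psi$ holds when its variables for finite $n$-ary relations range over $(\F(c)')_n$. By Lemma~\ref{finite}, $\psi^*$ is true in $K$.

Let $c$ witness $\psi^*$ in $L$. By the first property, $\F(c)'$ contains all finite subsets of $L$. By Lemma~\ref{finite} it contains no others. So $(\F(c)')_n$ is the family of all finite subsets of $L^n$, and $\psi$ is true in $L$.
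\end{proof}

\section{Proof of Theorem A and Theorem B}

\begin{keylemma}
Let $K|\kappa$ be a function field which is not exceptional. Then the finite subsets of $K$ form a definable family in the pair $(K,\kappa)$. If $\td(K|\kappa)\ge2$, they do so in the field $K$.
\end{keylemma}

\begin{proof}
It is enough to find a finite extension $K'$ of $K$ which satisfies $(*)$. We then apply Theorem~\ref{coding} to $K'$, intersect the members of the family with $K$, and use Lemma~\ref{finite}. If $\td(K|\kappa)\ge2$, then $K'$ is given by Theorem~\ref{constants}. If $\td(K|\kappa)=1$, some residue field $KP$ has an extension of even degree. By Galois theory, some finite extension $k$ of $KP$ contains a non-square $u$. Then $K'=Kk$ has a place of degree one over $k$, and $D=k$ is definable in the pair.
\end{proof}

We recall what weak second order logic can express in a field $L$. An element lies in the subring generated by a set $A$ if and only if it belongs to a finite ordered set, each member of which lies in $A\cup\{1\}$ or is a difference or product of earlier members. So we can speak of generated subrings and subfields. An element $x\ne0$ is algebraic over a subfield $F$ if and only if $x^{-1}\in F[x]$. So we can speak of relative algebraic closures, and of the algebraic independence of finitely many elements. If $z$ is transcendental over $F$, then $F$ is algebraically closed if and only if every non-unit of $F[z]$ is divisible by some $z-c$ with $c\in F$. Finally, $L$ has characteristic zero if and only if its prime ring is not a field.

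Write $K=\kappa(z_1,\dots,z_{d+1})$, where $z_1,\dots,z_d$ is a transcendence basis. Let $f_a(z_1,\dots,z_{d+1})=0$ be the irreducible equation over $\kappa$, with $a$ its tuple of coefficients. For a subfield $F\subset L$ and a tuple $b$ in $F$, consider the weak second order statement
\begin{itemize}
\item[] $\mathrm{Gen}(F,b)$: \ there is a zero $(y_1,\dots,y_{d+1})$ of $f_b$ which generates $L$ over $F$, and such that $y_1,\dots,y_d$ are algebraically independent over $F$.
\end{itemize}
The statement $\mathrm{Gen}(\kappa,a)$ is true in $K$. If $\mathrm{Gen}(F,b)$ is true in $L$, then every isomorphism $\kappa\to F$ which sends $a$ to $b$ extends to an isomorphism $K\to L$.

\begin{proof}[Proof of Theorem A]
To (1): By the Key Lemma, Theorem~\ref{transfer} applies to the pair $(K,\kappa)$. Every function field admits a discrete valuation. So $\theta=\mathrm{Gen}(\kappa,a)^*$ has the required property.

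To (2): Let $a'$ be a transcendence basis of $\kappa|\Q$. In every function field $L|\kappa$, the field $\kappa$ is the relative algebraic closure of $\Q(a')$. We use this description in place of the predicate, and apply Theorem~\ref{transfer} to the field $K$ with the constants $a,a'$.

To (3): If one of $K|\kappa$ and $L|\kappa$ is not exceptional, we apply (1) to it. Otherwise both are function fields of curves, and the argument is the classical one, see [Du], [P1], [C]. That $f_a$ has a zero with a coordinate outside $\kappa$ is a first order statement about the pair. So $K$ embeds in $L$ over $\kappa$, and by symmetry $L$ embeds in $K$. By the Hurwitz formula the genera are equal, and in genus $\geq2$ the embeddings are isomorphisms. In genus $0$ both curves are conics. By a theorem of Witt, the kernel of $\mathrm{Br}(\kappa)\to\mathrm{Br}(K)$ is generated by the quaternion algebra of the conic. The kernels for $K$ and $L$ coincide, so the conics are isomorphic.
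\end{proof}

\begin{proof}[Proof of Theorem B]
Assertion (1) follows from the Key Lemma and Theorem~\ref{transfer}.

To (2): Let $\lambda$ be the algebraic closure of $\Q$ in $L$. One weak second order formula defines $\kappa$ in $K$ and $\lambda$ in $L$. Only finitely many tuples in $L$ are zeros of the ideal of $a$ over $\Q$. One of them, say $b$, satisfies the same weak second order formulas as $a$ does in $K$. Indeed, otherwise a finite conjunction of formulas true of $a$ would be satisfied by no tuple of $L$, contrary to (1).

We identify $\Q(a)$ with $\Q(b)$. A polynomial over this field has a root in $\kappa$ if and only if it has one in $\lambda$. So every finite subextension of $\kappa|\Q(a)$ embeds in $\lambda$ over $\Q(a)$, and by compactness $\kappa$ does. In the same way $\lambda$ embeds in $\kappa$. An embedding of an algebraic extension into itself is onto, so there is an isomorphism $\kappa\to\lambda$ sending $a$ to $b$. Since $\mathrm{Gen}(\lambda,b)$ is true in $L$, we get $K\cong L$.

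To (3): Now $\kappa$ is the set of the elements of $K$ which are $2^n$-th powers for all $n$. This is a weak second order condition, since finite sequences of successive squares are maps on finite ordered sets. Let $\lambda$ be the set which it defines in $L$. We can also express that a tuple $b$ has the same ideal over $\Q$ as $a$: it is a zero of this ideal, and the coordinates which correspond to a transcendence basis chosen among those of $a$ are algebraically independent. By (1), $\lambda$ is an algebraically closed field, and $\mathrm{Gen}(\lambda,b)$ holds for such a tuple $b$, say with the zero $y$.

Let $\kappa_0\subset\kappa$ and $\lambda_0\subset\lambda$ be the algebraic closures of $\Q(a)$ and $\Q(b)$. Then $K_0=\kappa_0(z_1,\dots,z_{d+1})$ and $L_0=\lambda_0(y)$ are as required. Again by (1), $\td(\kappa|\Q)$ and $\td(\lambda|\Q)$ are equal, or are both infinite. If $K$ and $L$ have the same cardinality, these degrees are therefore equal. Then $a\mapsto b$ extends to an isomorphism $\kappa\to\lambda$, and $K\cong L$.

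For the last assertion, let $\psi$ be the following weak second order sentence. If $\kappa$ is a number field, we add a generator of $\kappa$ to the tuple $a$. Then $\psi$ says that the characteristic is zero, and that $\mathrm{Gen}(\Q(b),b)$ holds for some $b$ with the same ideal as $a$. If $\kappa$ is algebraically closed with $\td(\kappa|\Q)=r$ finite, $\psi$ says that $\lambda$ is an algebraically closed field of characteristic zero and transcendence degree $r$, and that $\mathrm{Gen}(\lambda,b)$ holds for some $b$ in $\lambda$ with the same ideal as $a$. In both cases $K$ is the only model of $\psi$ up to isomorphism, and $\psi^*$ is the required sentence.
\end{proof}

\end{document}
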